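\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{geometry}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\tilde w}
\newcommand{\tU}{\tilde U}
\newcommand{\bphi}{\bar\phi}

\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\title{Global Existence and Uniqueness of Regular Reflection of Weak Shocks with the Unsteady Transonic Small Disturbance Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reflection of a weak shock by a thin wedge, as modelled by the unsteady transonic small disturbance (UTSD) equation. The problem has one parameter $a$, and a two-shock pattern is locally possible exactly when $a\ge\sqrt2$.

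In \cite{CKK1} and \cite{CKK2}, this pattern was constructed in a bounded part of the subsonic region. We construct it in the whole half-plane, for every $a\ge\sqrt2$. We prove that it is unique in a class of weak solutions defined without any regularity or convexity of the shock. In this class the strong reflection does not occur.

The main tool for uniqueness is the integral method of \cite{Hu}, which compares two solutions with different free boundaries by means of a coercive estimate of the Rankine--Hugoniot function. We extend it to an unbounded subsonic region.

We also prove that the regular reflections of potential flow converge, after rescaling, to this solution. This justifies the UTSD approximation for regular reflection.
\end{abstract}

\section{Introduction}

In \cite{Mo} and \cite{HB}, formal asymptotic expansions reduced the reflection of a weak shock by a thin wedge to a problem for the UTSD equation. In \cite{CKK1} and \cite{CKK2}, regular reflection for this equation was formulated as a free boundary problem and solved near the reflection point, with the unbounded subsonic region cut off by an artificial boundary. Three questions were left by these works. Does the regular reflection exist in the whole half-plane? Is it unique? Is it the limit of actual gas flows? We answer all three affirmatively, taking potential flow as the model of the gas (Theorems \ref{thm:main} and \ref{thm:limit}).

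In this section we formulate the problem and describe its uniform states. We then recall what is known, fix the notation, define regular solutions and state the results.

\subsection{The UTSD Equation}

The equation is
\begin{equation}\label{utsd}
u_t+\left(\tfrac12u^2\right)_x+v_y=0,\qquad u_y=v_x .
\end{equation}
The wall is $\{y=0\}$, and $a>0$ measures the wedge angle against the strength of the incident shock.

\begin{problem}[Initial-boundary value problem]
Solve \eqref{utsd} for $y>0$, $t>0$, with $v=0$ on the wall, and with initial state $(u,v)=(0,0)$ for $x>ay$ and $(u,v)=(1,-a)$ for $x<ay$.
\end{problem}

A self-similar solution has the form $(u,v)=\nabla\phi(\xi,\eta)$, where $(\xi,\eta)=(x,y)/t$ lies in $\HH=\{\eta\ge0\}$. By a \emph{test function} we mean a Lipschitz function with compact support in $\HH$; it need not vanish on the wall. The equation and the wall condition together say that, for every test function $\zeta$,
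\begin{equation}\label{weak}
\iint_\HH\left(\tfrac12u^2-\xi u\right)\zeta_\xi+(v-\eta u)\zeta_\eta-2u\zeta=0 .
\end{equation}
Where $\phi$ is smooth,
\begin{equation}\label{nondiv}
(u-\xi)\phi_{\xi\xi}-\eta\phi_{\xi\eta}+\phi_{\eta\eta}=0 .
\end{equation}
This equation is elliptic, and the flow is strictly subsonic, if and only if
\[
u>r:=\xi+\tfrac14\eta^2 .
\]
The potentials of State (0), ahead of the incident shock, and of State (I), behind it, are
\[
\phi_0=0,\qquad \phi_1=\xi-a\eta-\xi_0,\qquad\text{where }\xi_0=a^2+\tfrac12 .
\]
The incident shock $\{\phi_1=0\}$ meets the wall at $P_0=(\xi_0,0)$. Put $\bphi=\min\{\phi_0,\phi_1\}$. For fixed $x$ and $y>0$ we have $r\to+\infty$ as $t\to0$, so the initial condition becomes a condition for large $r$.

\begin{problem}[Boundary value problem]\label{prob:bvp}
Find a locally Lipschitz function $\phi$ on $\HH$ that satisfies \eqref{weak}, has $u$ bounded, and equals $\bphi$ wherever $r$ is sufficiently large.
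\end{problem}

\subsection{State (II), Shock and Sonic Parabola}

A uniform state $(u,0)$ can be joined to State (I) by a straight shock through $P_0$ if and only if
\begin{equation}\label{cubic}
(u-1)^2\left(a^2-\tfrac12u\right)=a^2 .
\end{equation}
Besides $u=0$, the roots are $a^2+1\pm a\sqrt{a^2-2}$. They are real exactly when $a\ge\sqrt2$, which is the detachment value. The larger one gives the strong reflection. The smaller one gives the weak reflection, which we call State (II):
\[
u_2=a^2+1-a\sqrt{a^2-2}\in(2,3],\qquad \phi_2=u_2(\xi-\xi_0),\qquad U_2=u_2-1,\qquad m=a/U_2 .
\]
The corresponding shock is the line $\xi=\xi_0-m\eta$. Along it, $r$ decreases from $\xi_0$ at $\eta=0$ to $(1+u_2)/2<u_2$ at $\eta=2m$. The supersonic part of State (II) next to $P_0$ is therefore
\[
T=\{0\le\eta<2m,\ \ \xi<\xi_0-m\eta,\ \ r>u_2\}.
\]
It is empty when $a\le a_s=(1+\sqrt5/2)^{1/2}$. When $a>a_s$, it is a triangle bounded by the wall, the straight shock and an arc of the sonic parabola $\{r=u_2\}$.

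\subsection{Earlier Results}\label{sec:earlier}

For the UTSD equation, \v Cani\'c, Keyfitz and Kim treated a subsonic state at $P_0$ in \cite{CKK1} and a supersonic one in \cite{CKK2}; see also \cite{JKC}. These solutions are local. We know of no earlier global existence or uniqueness theorem. The passage from gas dynamics to \eqref{utsd} is formal in \cite{Mo,HB}. For Mach reflection, with $a<\sqrt2$, the equation and its relation to the Euler system have been studied numerically \cite{TH,Hew}.

For potential flow, global regular reflection was constructed by Chen and Feldman \cite{CF,CFbook}. Chen, Feldman and Xiang proved that the shock is convex \cite{CFX}, and that the solution is unique among those with a convex shock and the weak state at $P_0$ \cite{CFX2}. Elling \cite{El} excluded the strong reflection for certain configurations. The estimates in these works are for a fixed incident shock, and they do not give the weak shock limit. We now state the part of this theory that we use.

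Fix $\gamma>1$. A self-similar potential flow $\Psi(X)$ satisfies
\[
\operatorname{div}(\rho\vq)+2\rho=0,\qquad \vv=\nabla\Psi,\qquad \vq=\vv-X,
\]
where the density $\rho$, the sonic speed $c$ and the enthalpy $i$ are given by
\begin{equation}\label{bern}
c^2=\rho^{\gamma-1},\qquad i=\frac{c^2-1}{\gamma-1}=X\cdot\vv-\Psi-\tfrac12|\vv|^2 .
\end{equation}
Let the wedge have half-angle $\theta$, with its upper face on the positive $X_1$-axis. The half of the flow above the symmetry axis occupies $\Lambda=\{0<\arg X<\pi-\theta\}$. The gas at rest has $\Psi_0=0$. The state $\Psi_1$ behind the incident shock has density $\rho_1$, sonic speed $c_1$, enthalpy $i_1$ and velocity
\[
\vv_1=\kappa\eps(\cos\theta,-\sin\theta),\qquad \kappa=\frac2{\gamma+1}.
\]
The parameter $\eps>0$ is the strength of the incident shock.

\begin{theoremA}[{\cite[\S2.6 and Ch.~7]{CFbook}, \cite[\S7]{CFX}; summarized in \cite[\S\S2--4]{CFX2}}]
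Suppose $|\vv_1|\le c_1$. There is an angle $\theta_d\in(0,\pi/2)$ with the following properties. For $\theta_d<\theta<\pi/2$, exactly two uniform states slip along the wall and are joined to $\Psi_1$ by a compressive straight shock through the foot of the incident shock. They merge at $\theta=\theta_d$. Let $\Psi_2$, with velocity $\vv_2$, be the one of smaller density. There is a Lipschitz weak solution $\Psi$ in $\Lambda$ with the slip condition, called admissible, such that:
\begin{enumerate}
\item The reflected shock is a compressive $C^1$ curve from the foot of the incident shock to the symmetry axis, which it meets orthogonally. With $\partial\Lambda$ it bounds a convex region $D^\eps$ behind the incident shock. We have $\Psi\le\Psi_1$ in $D^\eps$, and $\Psi=\min\{\Psi_0,\Psi_1\}$ outside $D^\eps$.
\item $\Psi=\Psi_2$ in the triangle $T^\eps$ bounded by the wall, the straight reflected shock and the sonic circle of $\Psi_2$. If $\Psi_2$ is not supersonic at the foot of the incident shock, then $T^\eps$ is empty and the sonic arc means that point.
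\item On $\Omega^\eps=D^\eps\setminus\overline{T^\eps}$, the function $\Psi$ is $C^1$ up to the whole boundary, and $\nabla\Psi=\vv_2$ on the sonic arc. In $\Omega^\eps$ and on its open wall segment, $\Psi$ is smooth and $|\vq|<c$. The part of the shock that bounds $\Omega^\eps$ is strictly convex.
\end{enumerate}
\end{theoremA}

The scaling that leads to the UTSD equation is
\begin{equation}\label{scale}
X_1=1+\eps\xi,\qquad X_2=\sqrt{\eps/2}\;\eta,\qquad \Psi=\kappa\eps^2\phi^\eps,\qquad \frac{\theta}{\sqrt{2\eps}}\to a .
\end{equation}
We use the same letters for sets in the $X$-plane and for their images in the $(\xi,\eta)$-plane.

\subsection{Notations}

Open subsets of $\HH$ are relatively open, so they may contain points of the wall. Constants $C$ never depend on $\eps$. Besides $(\xi,\eta)$ we use the coordinates $(s,\eta)$, and we put
\[
s=1-r,\qquad s_0=1-\xi_0,\qquad w=\bphi-\phi,\qquad U=w_s .
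\]
The $\eta$-derivatives of $\phi,u,v$ are taken at fixed $\xi$. Those of $w$, $U$ and functions built from them are taken at fixed $s$. Behind the incident shock,
\begin{equation}\label{dict}
U=u-1,\qquad s+U=u-r,\qquad w_\eta=\tfrac\eta2U-(v+a).
\end{equation}

Suppose that $\phi$ solves Problem \ref{prob:bvp} and equals $\phi_0$ ahead of the incident shock. The function $\bphi$ also solves the equation, but has $v=-a$ on the wall behind $P_0$. Subtracting the two weak forms and changing variables, we get
\begin{equation}\label{weakw}
\iint_\HH\left(sU+\tfrac12U^2-\tfrac32w\right)\zeta_s+w_\eta\zeta_\eta=a\int_{s_0}^\infty\zeta(s,0)\,ds .
\end{equation}
Where $w$ is smooth,
\begin{gather}
(s+U)w_{ss}-\tfrac12w_s+w_{\eta\eta}=0,\label{eqw}\\
(s+U)U_{ss}+\left(U_s+\tfrac12\right)U_s+U_{\eta\eta}=0.\label{eqU}
\end{gather}
The \emph{RH function} is
\[
RH=\left(s+\tfrac12U\right)U^2+w_\eta^2 .
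\]
If $w=0$ ahead of a shock $s=S(\eta)$, the Rankine--Hugoniot conditions for the state behind it are $w_\eta=-S'U$ and $RH=0$. When $U\ne0$ they read
\begin{equation}\label{jump}
w_\eta=-S'U,\qquad U=-2\left(S+S'^2\right).
\end{equation}

\subsection{Regular Solutions and the Main Theorems}

\begin{definition}\label{def:reg}
Let $a\ge\sqrt2$. A solution $\phi$ of Problem \ref{prob:bvp} is \emph{regular} if it satisfies the following two conditions.
\begin{description}
\item[Two-Shock Condition] $\phi\le\bphi$ in $\HH$, and $\phi=\phi_0$ ahead of the incident shock.
\item[Subsonic Condition] $u\ge\min\{r,u_2\}$ almost everywhere in $\{\phi<\bphi\}$.
\end{description}
\end{definition}

The second condition holds if the flow behind the reflected shock is subsonic or sonic wherever it differs from State (II). So the definition allows both the weak and the strong reflection. It requires no regularity of the shock, and nothing at the far end of the subsonic region except that $u$ is bounded.

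\begin{theorem}[Main Theorem]\label{thm:main}
For every $a\ge\sqrt2$, Problem \ref{prob:bvp} has exactly one regular solution $\phi$. It has the following properties.
\begin{enumerate}
\item[(a)] The set $D=\{\phi<\bphi\}$ is $\{\xi<f(\eta)\}$, where $f\in C^1[0,\infty)$ is concave, $f(0)=\xi_0$ and $f'(0)=-m$.
\item[(b)] $\phi=\phi_2$ in $T$. In $\Omega=D\setminus\overline T$, $\phi$ is smooth up to the wall and $\max\{1,r\}<u\le u_2$.
\item[(c)] The velocity $(u,v)$ extends continuously from $D$ to $\overline D$, and its value at $P_0$ is the weak state $(u_2,0)$. At every point of the reflected shock, $u>1$ and the Rankine--Hugoniot conditions hold.
\item[(d)] $f(\eta)>1-\eta^2/4$ for all $\eta$. As $\eta\to\infty$, $f(\eta)+\eta^2/4\to1$ and the jump of $u$ tends to zero. As $r\to-\infty$, $u\to1$ uniformly.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:limit}
Let $a>\sqrt2$, and let $\eps\to0$ with $\theta/\sqrt{2\eps}\to a$. Then $\theta>\theta_d$ for small $\eps$, and the rescaled admissible solutions $\phi^\eps$ converge to the solution $\phi$ of Theorem \ref{thm:main}. The convergence is locally uniform in $\HH$, and it holds in $C^\infty_{loc}(\Omega)$. Moreover $\nabla\phi^\eps\to(u,v)$ and $(\rho-1)/(\kappa\eps)\to u$ in $L^p_{loc}(\HH)$ for all $p<\infty$, and the reflected shocks converge locally uniformly to the graph of $f$.
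\end{theorem}

\begin{remark}
We make no claim about $a<\sqrt2$, or about solutions with supersonic patches that violate the Subsonic Condition.
\end{remark}

\subsection{Structure of the Paper}

Section \ref{sec:fund} gives estimates for the potential flows that are uniform in $\eps$, and obtains a regular solution as their limit.

Section \ref{sec:prop} proves properties (a)--(d) for this limit. It also proves the coercive estimate $RH\ge Uw$.

Section \ref{sec:comp} proves uniqueness. The method comes from Hu \cite[\S2.5 and \S4.1]{Hu}, who built on a comparison identity of Chen and Feldman \cite{CFcomp}. One tests the difference of two equations with a function of the difference of the potentials. Between the two shocks the integrand reduces to the RH function, whose sign is known. Hu compared a solution with its mirror image, in a bounded region and for a nearly flat wedge. Here the wedge is thin and the subsonic region is unbounded, so we need a different proof of the coercive estimate and some control of infinity. The coercive estimate is available for only one of the two solutions, and it gives one inequality between them. Conservation of mass turns this inequality into equality.

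The appendices contain an integral estimate for a linear equation of mixed type and a lemma on boundary continuity.

\section{Uniform Estimates for Potential Flows}\label{sec:fund}

In this section we
\begin{itemize}
\item expand the equation and State (II) in $\eps$ (subsections \ref{sec:scaled}, \ref{sec:state2});
\item bound the velocity and compare it with the sonic speed (subsections \ref{sec:grad}, \ref{sec:riem});
\item pass to the limit (subsection \ref{sec:ell}).
\end{itemize}

\subsection{The Rescaled Equation}\label{sec:scaled}

{\em In this subsection $(u,v)=\nabla\phi^\eps$, and $O(\eps^k)$ stands for $\eps^k$ times a smooth function of $(\eps,\xi,\eta,\phi^\eps,u,v)$.}

We have $\vv=\kappa\eps(u,\sqrt{2\eps}\,v)$. With $B=\xi u+\eta v-\phi^\eps$, formula \eqref{bern} becomes
\begin{equation}\label{iexp}
i=\kappa\eps u+\kappa\eps^2\left(B-\tfrac\kappa2u^2\right)-\kappa^2\eps^3v^2 ,
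\end{equation}
and $\rho-1=i+\frac{2-\gamma}2i^2+O(\eps^3)$. Since $\kappa(\gamma+1)=2$,
\[
Z:=\frac{c^2-|\vq|^2}{2\eps}=u-r+O(\eps).
\]
The equation $(c^2I-\vq\otimes\vq):D^2\Psi=0$ becomes
\begin{equation}\label{Aeq}
A^{jk}\phi^\eps_{jk}=0,\qquad A=\begin{pmatrix}u-\xi&-\eta/2\\-\eta/2&1\end{pmatrix}+O(\eps),\qquad\det A=c^2Z .
\end{equation}
The weak form is $\iint(\rho\vv-(\rho-1)X)\cdot\nabla\zeta-2(\rho-1)\zeta=0$. After division by $\kappa\eps$ it becomes
\begin{equation}\label{weakeps}
\iint\left(u^2-\xi u-B+O(\eps)\right)\zeta_\xi+\left(2v-\eta u+O(\eps)\right)\zeta_\eta-\left(2u+O(\eps)\right)\zeta=0 .
\end{equation}
For $\eps=0$ this is twice \eqref{weak}, because every locally Lipschitz $\phi$ satisfies
\[
\iint_\HH(\phi-\eta\phi_\eta)\zeta_\xi+\eta\phi_\xi\zeta_\eta+2\phi_\xi\zeta=0 .
\]

\subsection{Asymptotics of State (II)}\label{sec:state2}

We first locate $\theta_d$. In the frame of the foot of the incident shock, the reflected shock is a steady oblique shock. The incident shock has speed $1+\eps/2+O(\eps^2)$. Hence the upstream Mach number $M$ and the required turning angle $\omega$ satisfy
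\[
M^2=1-\eps+O(\eps^2)+(1+O(\eps))\tan^2\theta,\qquad \sin\omega=\frac{\kappa\eps\sin\theta}{Mc_1}.
\]
The two states merge when $\omega$ equals the maximal turning angle $\omega_*(M)$ \cite[Ch.~7]{CFbook}. This angle is bounded below when $M$ stays away from $1$. As $M\downarrow1$, the shock polar is $\omega^2=p^2(M^2-1-p/\kappa)$ to leading order, where $p$ is the relative drop in speed. This gives the classical formula
\[
\omega_*^2=\left(\tfrac4{27}+o(1)\right)\kappa^2(M^2-1)^3 .
\]

Now take $\theta=\theta_d$ and let $\eps\to0$. Then $\omega\to0$, so $M\to1$ and $\theta_d\to0$. With $\mu=(M^2-1)/\eps>0$ we obtain
\[
\theta_d^2=(1+o(1))\,\eps(\mu+1),\qquad 27(\mu+1)=(4+o(1))\mu^3 .
\]
Since $4\mu^3-27\mu-27=(\mu-3)(2\mu+3)^2$, it follows that $\mu\to3$. Thus $\theta_d/\sqrt{2\eps}\to\sqrt2$.

Next let $\theta/\sqrt{2\eps}\to a>\sqrt2$. The rescaled potential $\phi_1^\eps$ of $\Psi_1$ converges to $\phi_1$. By \eqref{weakeps}, the equation for the rescaled velocity $(u,0)$ of a reflected state converges to \eqref{cubic}, in $C^1_{loc}$ as a function of $u$. The two nonzero roots of \eqref{cubic} are simple and exceed $1$. So they persist, and they give the two states of Theorem A. By \eqref{iexp}, the smaller root has the smaller density. Write $(u_2^\eps,0)$ for the rescaled velocity of $\Psi_2$. We have proved:

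\begin{proposition}\label{prop:state2}
If $\eps\to0$ and $\theta/\sqrt{2\eps}\to a>\sqrt2$, then $\theta>\theta_d$ for small $\eps$, and $u_2^\eps\to u_2$.
\end{proposition}

For the rest of this section we fix $a\ge\sqrt2$ and a sequence $\eps\to0$ along which
\[
\theta>\theta_d,\qquad\theta/\sqrt{2\eps}\to a,\qquad u_2^\eps\to u_2 .
\]
For $a=\sqrt2$ such a sequence exists by a diagonal argument, since $u_2$ is continuous in $a$.

\subsection{Gradient Estimates}\label{sec:grad}

{\em In this subsection and the next we work in the $X$-plane, with $\eps$ fixed and small, and $\Omega^\eps$ is open in $\mathbb R^2$.}

Ellipticity gives $\det D^2\Psi\le0$ in $\Omega^\eps$, with equality only where $D^2\Psi=0$. The function $\Psi$ is analytic there. It is not affine, because the two slip conditions give $\vv=0$ at the vertex, whereas $\vv_2\ne0$. So $\nabla\Psi$ is an orientation-reversing local diffeomorphism on a dense open subset of $\Omega^\eps$.

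In the velocity plane use polar coordinates centred at $\vv_1$:
\[
\vv=\vv_1+p(\cos\alpha,\sin\alpha).
\]
Let $\alpha_2$ be the angle of $\vv_2$. The segment from $\vv_2$ to $0$ is a graph $p=p_w(\alpha)$ over $\alpha_2\le\alpha\le\pi-\theta$. We follow $\partial\Omega^\eps$ counterclockwise from the vertex.
\begin{itemize}
\item On the wall, $\vv$ moves from $0$ to $\vv_2$ within the line through these points. On the sonic arc it stays at $\vv_2$.
\item On the shock, $\vv-\vv_1$ is a positive multiple of the outer normal. By strict convexity, $\alpha$ increases strictly from $\alpha_2$ to $\pi-\theta$. The image is a continuous graph $p=p_s(\alpha)>0$.
\item On the symmetry axis, $\vv$ returns to $0$ within the line through $0$ and $\vv_1$.
\end{itemize}

Call a velocity \emph{good} if it is a regular value of $\nabla\Psi$ in $\Omega^\eps$, and lies neither on the graph of $p_s$ nor on a line through two of $0,\vv_1,\vv_2$. Almost every velocity is good. By degree theory, the number of preimages of a good velocity is minus the winding number of $\nabla\Psi(\partial\Omega^\eps)$ around it.

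To compute this winding number, we may replace the images of the wall and of the axis by straight segments. The result is
\[
\mathbf 1_{\{p<p_s(\alpha)\}}-\mathbf 1_{\{p<p_w(\alpha)\}}\quad\text{if }\alpha_2<\alpha<\pi-\theta,
\]
and zero for other $\alpha$. It cannot be positive, so $p_s\le p_w$. Hence a good velocity has exactly one preimage if it lies in
\[
\mathcal H=\{\alpha_2<\alpha<\pi-\theta,\ p_s(\alpha)<p<p_w(\alpha)\},
\]
and none otherwise. The points with good velocity are dense in $\Omega^\eps$, so
\begin{equation}\label{image}
\nabla\Psi(\overline{\Omega^\eps})\subset\overline{\mathcal H}.
\end{equation}
The set $\mathcal H$ lies in the triangle with vertices $0,\vv_1,\vv_2$. Rescaling and using the area formula, we conclude:

\begin{proposition}\label{prop:grad}
Almost everywhere, $\nabla\phi^\eps$ lies in the closed triangle with vertices $(0,0)$, $\nabla\phi_1^\eps$, $(u_2^\eps,0)$. Moreover
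\[
\iint_{\Omega^\eps}|\det D^2\phi^\eps|\,d\xi\,d\eta\le C .
\]
\end{proposition}

\subsection{Comparison of the Velocity and the Sonic Speed}\label{sec:riem}

Put $\ell=2(c-c_1)/(\gamma-1)$. On the shock, the jump relations give
\[
p^2=\frac{2(\rho-\rho_1)(i-i_1)}{\rho+\rho_1},\qquad\rho>\rho_1 .
\]
Since $p\le C\eps$, we have $\rho-\rho_1\le C\eps$. Expand about the mean density $\bar\rho=(\rho+\rho_1)/2$. Both $p$ and $\ell$ equal $(\rho-\rho_1)c(\bar\rho)/\bar\rho$ up to an error $C\eps^3$. So
\begin{equation}\label{onshock}
p-\ell\ge-C\eps^3\quad\text{on the shock}.
\end{equation}

We carry this inequality into $\Omega^\eps$ along rays of the velocity plane. Apply Sard's theorem to the function $\alpha(\nabla\Psi(X))$. For almost every $\alpha$, no critical point of $\nabla\Psi$ in $\Omega^\eps$ is mapped to the ray of angle $\alpha$. Fix such an $\alpha\in(\alpha_2,\pi-\theta)$ with $p_s(\alpha)<p_w(\alpha)$. Every point of the ray with $p_s<p<p_w$ is good, so these points have preimages forming a smooth curve $X(p)$.

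By \eqref{bern}, $di=-\vq\cdot d\vv$, and $d\ell=di/c$. Along the curve, therefore,
\[
\frac d{dp}(p-\ell)=1+\frac{\vq\cdot(\cos\alpha,\sin\alpha)}c>0 .
\]
Let $X_*$ be a cluster point of $X(p)$ as $p\downarrow p_s(\alpha)$. If $X_*$ were interior, $\nabla\Psi$ would be a local diffeomorphism there, which contradicts \eqref{image}. The velocity at $X_*$ is not on the lines that contain the images of the wall, the sonic arc and the axis. So $X_*$ is on the shock, and \eqref{onshock} holds along the whole curve. These curves are dense in $\Omega^\eps$, and we obtain:

\begin{proposition}\label{prop:riem}
In $\Omega^\eps$,
\[
|\vv-\vv_1|\ge\frac{2(c-c_1)}{\gamma-1}-C\eps^3 .
\]
\end{proposition}

\subsection{Elliptic Estimates and Passage to the Limit}\label{sec:ell}

{\em We return to the $(\xi,\eta)$-plane.}

The rescaled domains $\Lambda$ exhaust $\HH$. By Proposition \ref{prop:grad}, a subsequence of $\phi^\eps$ converges locally uniformly to a Lipschitz function $\phi$. Its gradient lies in the triangle
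\[
\triangle=\operatorname{conv}\{(0,0),(1,-a),(u_2,0)\}.
\]

A compressive shock is supersonic on its upstream side, so the reflected shock does not meet the sonic disc of $\Psi_1$. This disc contains the vertex. Hence its part in $\Lambda$ lies in $D^\eps$. The rescaled discs converge to $\{r<1\}$. It follows that, on bounded sets, $D^\eps=\{\xi<f^\eps(\eta)\}$, where $f^\eps$ is concave and
\[
1-\tfrac14\eta^2-o(1)\le f^\eps(\eta)\le\xi_0-m\eta+o(1),\qquad f^\eps(0)\to\xi_0 .
\]
The upper bound is given by the tangent at $\eta=0$. Along a further subsequence, $f^\eps$ converges locally uniformly on $[0,\infty)$ to a concave function $f$, with $f(0)=\xi_0$ and $f'\le-m$.

Put $D=\{\xi<f(\eta)\}$ and $\Omega=D\setminus\overline T$. Then $\{s>0\}\subset\Omega$. The triangles $T^\eps$ converge to $T$; if $T$ is empty, they are empty or shrink to $P_0$. Therefore $\phi=\bphi$ outside $D$, $\phi=\phi_2$ in $T$, and $\phi\le\bphi$ everywhere.

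Let $\Omega^e$ be the union of $\Omega$ and its mirror image in the wall. Extend $\phi^\eps$ evenly in $\eta$. By the slip condition, the extension is a smooth elliptic solution of \eqref{Aeq} near any given compact subset of $\Omega^e$, once $\eps$ is small.

We now bound $Z$ from below, by a rescaled form of the ellipticity principle of Elling and Liu \cite{EL}. Let $B_R(x_0)\Subset\Omega^e$, and suppose that
\[
Z-\delta\left(R^2-|x-x_0|^2\right),\qquad x=(\xi,\eta),\quad 0<\delta\le1,
\]
has a negative minimum over the closed ball. It is attained at an interior point, where
\begin{equation}\label{touch}
|\nabla Z|\le2R,\qquad A^{jk}Z_{jk}\ge-2\delta\operatorname{tr}A .
\end{equation}
The two components of $\nabla Z$ and equation \eqref{Aeq} form a linear system for the three entries of $D^2\phi^\eps$. For $\eps=0$, the components of $\nabla Z$ determine $\phi_{\xi\xi}$ and $\phi_{\xi\eta}$, and the equation then determines $\phi_{\eta\eta}$. So the system is uniformly invertible for small $\eps$, and $|D^2\phi^\eps|\le C$ at this point.

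Third derivatives enter $A^{jk}Z_{jk}$ only through $A^{jk}\phi^\eps_{jkl}$, and we eliminate them by differentiating \eqref{Aeq}. What remains is a polynomial in $D^2\phi^\eps$, with coefficients smooth in $(\eps,x,\phi^\eps,\nabla\phi^\eps)$. For $\eps=0$, differentiation of \eqref{nondiv} in $\xi$ shows that this polynomial is
\[
u_\xi(1-u_\xi)-\tfrac12\le-\tfrac14 .
\]
Hence $A^{jk}Z_{jk}\le-\frac14+C\eps$ at our point. This contradicts \eqref{touch} if $\delta$ is small, independently of $\eps$. So $Z(x_0)\ge\delta R^2$ for all small $\eps$.

Equation \eqref{Aeq} is thus uniformly elliptic on compact subsets of $\Omega^e$. The two-dimensional $C^{1,\alpha}$ estimate \cite[Theorem 12.4]{GT} and Schauder theory give $\phi^\eps\to\phi$ in $C^\infty_{loc}(\Omega^e)$, with $u>r$ in $\Omega^e$. The remaining regions carry uniform states, so $\nabla\phi^\eps\to\nabla\phi$ almost everywhere in $\HH$. Passing to the limit in \eqref{weakeps} gives \eqref{weak}.

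Since $r<u\le u_2$ in $\Omega$, we have $\Omega=D\cap\{r<u_2\}$, and $\Omega^e$ is convex. Also $r\le\max\{\xi_0,u_2\}$ in $D$, so $\phi=\bphi$ for large $r$. Finally, $w\ge0$ solves \eqref{eqw} in $\Omega$, with $w_\eta=-a$ on the wall. By the strong maximum principle, $w>0$ in $\Omega$. We have reached the conclusion of this section.

\begin{proposition}\label{prop:exist}
The limit $\phi$ is a regular solution, with $\{\phi<\bphi\}=D$ and $\phi=\phi_2$ in $T$. It is smooth in $\Omega=D\cap\{r<u_2\}$, and there
\[
u>r,\qquad(u,v)\in\triangle,\qquad\iint_\Omega|\det D^2\phi|<\infty .
\]
\end{proposition}

\section{Estimates for the Limit Solution}\label{sec:prop}

Subsection \ref{sec:far} applies to every regular solution. In the other subsections $\phi$ is the solution of Proposition \ref{prop:exist}, and its reflected shock is written as
\[
s=S(\eta)=1-f(\eta)-\tfrac14\eta^2\le0 .
\]

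\subsection{Estimates in the Far Field}\label{sec:far}

Let $\phi$ be any regular solution, let $M_0=\sup|U|$, and put $s_*=2M_0+1$. In $\{s>s_*\}$ we have $s/2\le s+U\le3s/2$. The even extension of $w+a\eta$ is a Lipschitz weak solution of a locally uniformly elliptic quasilinear equation there, so it is smooth.

The bounded function $U$ solves
\[
\left((s+U)U_s\right)_s-\tfrac12U_s+U_{\eta\eta}=0 .
\]
For large $s'$, rescale the box $\{|s-s'|<s'/4,\ |\eta-\eta'|<\sqrt{s'}\}$ to unit size. The De Giorgi and Schauder estimates \cite[Ch.~8]{GT} give $|U_s|\le C/s$.

Let $\mathcal P=(s+U)\partial_s^2-\frac12\partial_s+\partial_\eta^2$, so that $\mathcal Pw=0$. Since $w$ vanishes for very negative $s$ and $U$ is bounded, $C_0=\sup_\eta w(s_*,\eta)$ is finite. For $\lambda,\delta>0$ set
\[
\psi=C_0+2a\lambda e^{-\eta/\lambda}+\frac{4as}\lambda+\delta\left(s^{5/4}+\tfrac1{16}\log(1+\eta^2)\right).
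\]
In $\{s>s_*\}$ we have $\mathcal Ps^{5/4}\le-\frac5{32}$, and so $\mathcal P\psi<0$. The function $\psi-w$ is positive on $\{s=s_*\}$ and tends to $+\infty$ at infinity. On the wall, $(\psi-w)_\eta=-a<0$. Hence $w\le\psi$.

Let $\delta\to0$ and then choose $\lambda=\sqrt s$. This gives $w\le C_0+6a\sqrt s$. Interpolating between the bounds for $w$ and $w_{ss}$, we obtain:

\begin{proposition}\label{prop:far}
Every regular solution satisfies $0\le w\le C(1+|s|)^{1/2}$. For large $s$ it is smooth, with $|U|\le Cs^{-1/4}$ and $|U_s|\le C/s$.
\end{proposition}

\subsection{Monotonicity of the Potential}

In $\Omega$ we have $U>-s$, so $U>0$ in $\Omega\cap\{s\le0\}$. For $K,\delta>0$, consider
\[
U-8\delta s+\delta\eta^2\qquad\text{on }\{0<s<K\},
\]
with $U$ extended evenly in $\eta$. At an interior minimum we would have $U_s=8\delta$, $U_{ss}\ge0$ and $U_{\eta\eta}\ge-2\delta$. Then the left side of \eqref{eqU} would be positive, which is impossible.

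The function tends to $+\infty$ as $|\eta|\to\infty$, and its lower limit as $s\downarrow0$ is nonnegative. It is therefore at least $-CK^{-1/4}-8\delta K$ in the strip. Letting $\delta\to0$ and then $K\to\infty$, we get $U\ge0$. Since $w$ vanishes on the shock and is positive in $\Omega$, $U$ is not identically zero there. The strong maximum principle gives
\begin{equation}\label{Upos}
U>0\quad\text{in }\Omega .
\end{equation}

\subsection{Coercivity of the RH Function}

Fix a point of $\Omega$. Put $w^\eps=\phi_1^\eps-\phi^\eps$, and let $(U^\eps,V^\eps)=\nabla(\phi^\eps-\phi_1^\eps)$ in the variables $(\xi,\eta)$. At this point $U^\eps\to U>0$ and $V^\eps\to V:=v+a$. Therefore
\[
\frac{|\vv-\vv_1|}{\kappa\eps}=\sqrt{(U^\eps)^2+2\eps(V^\eps)^2}=U^\eps+\eps\frac{V^2}U+o(\eps).
\]
On the other hand, \eqref{iexp} gives
\[
\frac{i-i_1}{\kappa\eps}=U^\eps+\eps\left(\xi U+\eta V+w-\tfrac\kappa2U(u+1)\right)+o(\eps),\qquad
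\frac{c+c_1}2=1+\tfrac{\gamma-1}4\kappa\eps(u+1)+o(\eps).
\]
The quantity $\ell$ of subsection \ref{sec:riem} equals $2(i-i_1)/(c+c_1)$. So
\[
\frac\ell{\kappa\eps}=U^\eps+\eps\left(\xi U+\eta V+w-U-\tfrac12U^2\right)+o(\eps).
\]
In the inequality of Proposition \ref{prop:riem}, the leading terms $U^\eps$ cancel. The next terms give
\[
V^2-\eta UV+\left(1-\xi+\tfrac12U\right)U^2\ge Uw .
\]
By \eqref{dict}, the left side is $RH$. We have proved the following counterpart of the estimate in \cite[\S2.5]{Hu}.

\begin{proposition}\label{prop:RH}
In $\Omega$, $RH\ge Uw>0$.
\end{proposition}

\subsection{Separation of the Shock from the Sonic Parabola}

Suppose that $S(\eta_0)=0$. Then $\eta_0>0$, since $S(0)=s_0<0$. We estimate $w$ near $(0,\eta_0)$ from below and from above.

Choose $n$ with $\pi/(2n)<\eta_0$, and consider
\[
\psi=s^{7/4}\cos n(\eta-\eta_0)\quad\text{on the rectangle}\quad 0<s<\frac7{16n^2},\quad|\eta-\eta_0|<\frac\pi{2n}.
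\]
Since $U>0$ and $\psi_{ss}>0$,
\[
\mathcal P\psi\ge\left(\tfrac7{16}-n^2s\right)s^{3/4}\cos n(\eta-\eta_0)\ge0 .
\]
The function $\psi$ vanishes on three sides of the rectangle, and $w$ is positive on the closed fourth side. By the maximum principle, for some $\delta>0$,
\begin{equation}\label{lower}
w\ge\delta\psi\quad\text{in the rectangle}.
\end{equation}

The function $S+\frac14(\eta-\eta_0)^2$ is convex, and $S$ has a maximum at $\eta_0$. Hence $S\ge-\frac14(\eta-\eta_0)^2$. For small $\lambda>0$, put
\[
\hat w(s,\eta)=\lambda^{-4}w(\lambda^2s,\eta_0+\lambda\eta),\qquad\hat U=\hat w_s\ge0 .
\]
In $\{|\eta|\le1\}$, the function $\hat w$ is a weak solution of the same equation as $w$, and it vanishes for $s\le-1$. Use the test function $(2-s)^+\chi(\eta)$, where $\chi=((1-\eta^2)^+)^4$. We have $\chi+|\chi''|\le C\chi^{1/2}$, and $\hat w\le\int_{-1}^2\hat U\,ds$ for $s\le2$. Thus, with all integrals taken over $(-1,2)\times(-1,1)$,
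\[
\iint\hat U^2\chi\le C\iint(\hat U+\hat w)(\chi+|\chi''|)\le C\iint\hat U\chi^{1/2}\le C\left(\iint\hat U^2\chi\right)^{1/2}.
\]
It follows that $\int\hat w(1,\eta)\chi\,d\eta\le C$, uniformly in $\lambda$. But \eqref{lower} gives $\hat w(1,\eta)\ge\frac\delta2\lambda^{-1/2}$ for $|\eta|\le1$. This is a contradiction for small $\lambda$, so
\begin{equation}\label{Sneg}
S(\eta)<0\quad\text{for all }\eta\ge0 .
\end{equation}

\subsection{Continuity of the Velocity up to the Boundary}

Put $z=s+U=u-r$. By \eqref{nondiv},
\[
-\det D^2\phi=U_\eta^2+zU_s^2 ,
\]
and this is integrable over $\Omega$ by Proposition \ref{prop:exist}. We also have
\[
\nabla z^{3/2}=\tfrac32z^{1/2}(1+U_s,\,U_\eta),\qquad\nabla w_\eta=\left(U_\eta,\ \tfrac12U-zU_s\right)
\]
in the variables $(s,\eta)$. So $z^{3/2}$ and $w_\eta$ belong to $H^1$ on bounded parts of $\Omega$. By \eqref{dict} and reflection,
\[
\mathbf F=\left((u-r)^{3/2},\ v-\tfrac\eta2u\right)
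\]
belongs to $H^1$ on bounded parts of $\Omega^e$. The velocity is a continuous function of the position and of $\mathbf F$. In particular it has a boundary trace, which is attained along almost every line $\eta=\text{const}$.

We identify this trace. As a point of $\Omega$ approaches the sonic arc, $r<u\le u_2$ forces $u\to u_2$. Since $(u,v)\in\triangle$, it follows that $(u,v)\to(u_2,0)$.

On the part of the shock that bounds $\Omega$, the trace satisfies the Rankine--Hugoniot conditions almost everywhere, by \eqref{weakw} and the vanishing of $w$ there. By \eqref{Sneg}, it also satisfies $U\ge-S>0$. So it is given by \eqref{jump}. Since $f'$ is monotone, the trace has one-sided limits at every point of $\partial\Omega^e$.

Differentiating \eqref{nondiv} shows that each of $u$ and $v$ solves a linear elliptic equation without zeroth order term in $\Omega^e$. Lemma \ref{lem:cont} now applies, and $(u,v)$ is continuous on $\overline{\Omega^e}$.

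If $T$ is empty, then $P_0\in\partial\Omega^e$, and $v(P_0)=0$ because $v$ is odd in $\eta$. By \eqref{jump}, $u(P_0)$ solves \eqref{cubic}. As $1<u(P_0)\le u_2$, we get $u(P_0)=u_2$. In both cases the velocity is continuous on $\overline D$. The relation $f'=-(v+a)/(u-1)$ then shows that $f\in C^1[0,\infty)$ and $f'(0)=-m$.

\subsection{Decay along the Shock}

By \eqref{weakw} and Proposition \ref{prop:far}, Lemma \ref{lem:int} applies with $k=w$, $b=U/2$, $g=0$ and $a_*=a$. So $w(s_1,\cdot)$ is integrable for large $s_1$. For large $\eta$, the inequality $U\ge\max\{-s,0\}$ in $\Omega$ gives
\[
\tfrac12S(\eta)^2\le w(0,\eta)\le w(s_1,\eta).
\]
Thus $S\in L^2(0,\infty)$. By \eqref{jump}, $S'^2\le-S\le C$, so $S$ is Lipschitz. Hence $S\to0$ as $\eta\to\infty$. On the shock $0<U\le-2S$, so the jump of $u$ also tends to zero. Collecting the results of this section, we have:

\begin{proposition}\label{prop:summary}
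The solution of Proposition \ref{prop:exist} has properties (a)--(d) of Theorem \ref{thm:main}.
\end{proposition}

\section{Integral Comparison}\label{sec:comp}

{\em In this section we use the coordinates $(s,\eta)$. The functions $w,U$ belong to the solution of Proposition \ref{prop:exist}, and $\tw,\tU$ belong to an arbitrary regular solution.}

Definition \ref{def:reg} says that
\begin{equation}\label{class}
\tU\ge\min\{-s,U_2\}\ \text{ a.e. in }\{\tw>0\},\qquad\nabla\tw=0\ \text{ a.e. in }\{\tw=0\}.
\end{equation}
Put $b=(U+\tU)/2$ and $h=w-\tw$. The wall terms in \eqref{weakw} cancel when we subtract, so
\begin{equation}\label{diff}
\iint_\HH(s+b)h_s\zeta_s+\tfrac32h_s\zeta+h_\eta\zeta_\eta=0
\end{equation}
for every test function $\zeta$. This identity holds across both reflected shocks. By Proposition \ref{prop:far}, $b$ satisfies the hypotheses of Lemma \ref{lem:int}. We prove successively that
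\begin{itemize}
\item $\tw\ge w$ in $T$ (subsection \ref{sec:super});
\item $\tw\ge w$ in $\HH$ (subsection \ref{sec:between});
\item $\tw=w$ (subsection \ref{sec:mass}).
\end{itemize}

\subsection{Comparison in the Supersonic Region}\label{sec:super}

Assume that $T$ is not empty, and work in $\{s<-U_2\}$. There $U$ takes only the values $0$ and $U_2$. By \eqref{class}, either $\tU=0$ or $\tU\ge U_2$, almost everywhere. Put
\[
\sigma=\sqrt{-s-U_2/2},\qquad Q(p)=\tfrac12p(p-U_2),\qquad\text{so that}\quad sp+\tfrac12p^2=Q(p)-\sigma^2p .
\]
Then $Q(U)=0$ and $Q(\tU)\ge0$.

We integrate once in $s$, as in the Baiocchi transform \cite{Ba}. Let
\[
H=\int_{-\infty}^s(\tw-w)\,ds',
\]
extended evenly in $\eta$. Integration of \eqref{diff} gives, in distributions,
\[
\sigma^2H_{ss}+\tfrac32H_s-H_{\eta\eta}=Q(\tU).
\]
With $\tau=-2\sigma$ and $G=H/\tau^2$, this becomes
\[
G_{\tau\tau}-G_{\eta\eta}=\frac{6G+Q(\tU)}{\tau^2}.
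\]
Here $\tau^2\ge2U_2$. The function $G$ is bounded, and it vanishes for $\tau\le\tau_0$, for some $\tau_0$. By d'Alembert's formula, $n(\tau)=\sup_\eta\max\{-G,0\}$ satisfies $n(\tau)\le C\int_{\tau_0}^\tau n$. So $n=0$, that is, $H\ge0$.

At each point of $T$ we therefore have $\int_{-\infty}^s\tw\ge\int_{-\infty}^sw>0$. Since $\tw$ is nondecreasing in $s$ in this region, $\tw>0$ in $T$. By \eqref{class}, $\tU\ge U_2=U$ almost everywhere in $T$. Integrating in $s$ from the straight shock, where $w=0$, we get
\begin{equation}\label{inT}
\tw\ge w\quad\text{in }\overline T .
\end{equation}

\subsection{Integral between the Two Free Boundaries}\label{sec:between}

Let $\beta(t)=t^+-\log(1+t^+)$. Then $\beta'$ is Lipschitz, $0\le\beta'\le1$, and $\beta''>0$ for $t>0$. Use $\beta'(h)\zeta$ as the test function in \eqref{diff}. For $k=\beta(h)$ we get
\[
\iint_\HH\left((s+b)k_s-\tfrac32k\right)\zeta_s+k_\eta\zeta_\eta+g\zeta=0,
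\]
where
\[
g=\mathbf 1_{\{h>0\}}\,\beta''(h)\,E,\qquad E=(s+b)h_s^2+h_\eta^2 .
\]
On $\{h>0\}$ we have $w>0$, so by \eqref{inT} this set lies in $\Omega$. In $\Omega$ we have $-s<U_2$ and $s+U>0$. We consider two parts of $\{h>0\}$.

1) Where $\tw>0$, the point is behind both shocks. By \eqref{class}, $s+\tU\ge0$, and hence $s+b>0$. So $E\ge0$, with equality only where $\nabla h=0$.

2) Where $\tw=0$, the point is between the shocks. There $\nabla h=\nabla w$ and $b=U/2$ almost everywhere. So $E$ is the RH function of $w$, and Proposition \ref{prop:RH} gives
\[
E=RH\ge Uw>0 .
\]

Thus $g\ge0$. Also $0\le k\le w$, and $k_s$ is bounded. Lemma \ref{lem:int}, with $a_*=0$, gives $g=0$. Hence $\nabla h=0$ almost everywhere in $\{h>0\}$, and $h^+$ is constant. It vanishes for very negative $s$, so
\begin{equation}\label{order}
\tw\ge w\quad\text{in }\HH .
\end{equation}

\subsection{Conservation of Mass and Conclusion}\label{sec:mass}

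Now take $k=\tw-w$, which is nonnegative by \eqref{order}. By \eqref{diff} and Proposition \ref{prop:far}, it satisfies the hypotheses of Lemma \ref{lem:int} with $g=0$ and $a_*=0$. So $k=0$ for large $s$.

In $\Omega$ we have $\tw\ge w>0$, and therefore $s+b\ge(s+U)/2>0$. Equation \eqref{diff} is locally uniformly elliptic there, with locally bounded coefficients. Since $\Omega$ is connected, Harnack's inequality \cite[Theorem 8.20]{GT} gives $k=0$ in $\Omega$.

At almost every point outside $\Omega$, either $U=0$ and $s<0$, or $U=U_2$ and $s<-U_2$. In both cases $U\le\min\{-s,U_2\}$. So \eqref{class} gives $k_s\ge0$ almost everywhere in $\{k>0\}$, and thus almost everywhere in $\HH$. A nonnegative function that is nondecreasing in $s$ and vanishes for large $s$ is zero. Hence $\tw=w$.

The regular solution is therefore unique. Together with Propositions \ref{prop:exist} and \ref{prop:summary}, this proves Theorem \ref{thm:main}.

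Finally, let $a>\sqrt2$. By Proposition \ref{prop:state2}, Section \ref{sec:fund} applies to every sequence $\eps\to0$ with $\theta/\sqrt{2\eps}\to a$. Each such sequence has a subsequence along which the convergences stated in Theorem \ref{thm:limit} hold; for the density this follows from \eqref{iexp}. The limit is always the unique regular solution. So the whole family converges, and Theorem \ref{thm:limit} is proved.

\appendix

\section{An Integral Estimate for a Linear Equation of Mixed Type}

No sign condition on $s+b$ is imposed in the following lemma.

\begin{lemma}\label{lem:int}
Let $b$ be a bounded measurable function on $\HH$ that, for large $s$, is smooth and satisfies $|b_s|\le C/s$. Let $k$ be locally Lipschitz and vanish for sufficiently negative $s$, with
\[
|k_s|\le C,\qquad 0\le k\le C(1+|s|)^{1/2}.
\]
Let $g\ge0$ be locally integrable, and let $a_*\ge0$. Suppose that, for every test function $\zeta$,
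\[
\iint_\HH\left((s+b)k_s-\tfrac32k\right)\zeta_s+k_\eta\zeta_\eta+g\zeta=a_*\int_{s_0}^\infty\zeta(s,0)\,ds .
\]
Then, for every sufficiently large $s_1$,
\[
\int_0^\infty k(s_1,\eta)\,d\eta+\iint_{\{s<s_1\}}g\le C(s_1)\,a_* .
\]
\end{lemma}

\begin{proof}
For large $L$ let $\chi(\eta)=1/\cosh(\eta/L)$. Then $\chi'(0)=0$, $|\chi''|\le\chi/L^2$ and $\int_0^\infty\chi\le2L$. Define
\[
K=\int_0^\infty k\chi\,d\eta,\qquad N=\int_0^\infty(s+b)k\chi\,d\eta,\qquad J=\int_0^\infty\left((s+b)k_s-\tfrac32k\right)\chi\,d\eta .
\]
Take $\zeta=\psi(s)\chi(\eta)$. This is justified by truncating in $\eta$, after moving the $\eta$-derivative from $k$ to $\zeta$. For almost every $s>1$ we get
\[
J(s)=\iint_{\{s'<s\}}(g\chi-k\chi'')-a_*(s-s_0)\ge\iint_{\{s'<s\}}g\chi-a_*(s-s_0)-\frac{Cs^{3/2}}L .
\]
For $s\ge s_1$, with $s_1$ large and independent of $L$, we have $\frac12sK\le N\le(s+C)K$ and
\[
N'=J+\tfrac52K+\int_0^\infty b_sk\chi\,d\eta\ge J+\frac9{4s}N .
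\]
So $(s^{-9/4}N)'\ge s^{-9/4}J$. Integrate from $s_1$ to $L^2$, and use $N(L^2)\le CL^4$. This gives
\[
s_1^{-9/4}N(s_1)+\left(\int_{s_1}^{L^2}s^{-9/4}\,ds\right)\iint_{\{s<s_1\}}g\chi\le Ca_*+CL^{-1/2}.
\]
As $L\to\infty$, $\chi$ increases to $1$, and the lemma follows by monotone convergence.
\end{proof}

\section{Boundary Continuity from the Maximum Principle}

The following is a variant of the Courant--Lebesgue argument.

\begin{lemma}\label{lem:cont}
Let $\mathcal O\subset\mathbb R^2$ be a convex domain. Let $\mathbf u=\Theta(x,\mathbf F(x))$, where $\Theta:\mathbb R^2\times\mathbb R^2\to\mathbb R^2$ is continuous, $\mathbf F$ is continuous in $\mathcal O$, and $\mathbf F\in L^\infty\cap H^1$ on bounded parts of $\mathcal O$. Assume that:
\begin{enumerate}
\item the trace $\Theta(x,\mathbf F|_{\partial\mathcal O})$ agrees almost everywhere with a function $\mathbf u_b$ that has one-sided limits at every point of $\partial\mathcal O$;
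\item each component of $\mathbf u$ satisfies the maximum and minimum principles on relatively compact subdomains.
\end{enumerate}
Then $\mathbf u$ extends continuously to $\overline{\mathcal O}$.
\end{lemma}

\begin{proof}
Fix $x_0\in\partial\mathcal O$. For small $t$, the set $\Gamma_t=\partial B_t(x_0)\cap\mathcal O$ is a single arc. For almost every $t$, $\mathbf F$ is absolutely continuous on $\Gamma_t$, and the limits of $\mathbf u$ at its two ends are the values of $\mathbf u_b$. By the Cauchy--Schwarz inequality,
\[
\int_0^{t_0}\left(\operatorname{osc}_{\Gamma_t}\mathbf F\right)^2\frac{dt}t\le C\iint_{B_{t_0}(x_0)\cap\mathcal O}|\nabla\mathbf F|^2<\infty .
\]
So there are such radii $t_j\to0$ with $\operatorname{osc}_{\Gamma_{t_j}}\mathbf u\to0$. Hence the two one-sided limits of $\mathbf u_b$ at $x_0$ agree. This holds at every boundary point, so we may take $\mathbf u_b$ continuous. We then have
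\begin{equation}\label{arcs}
\sup_{\Gamma_{t_j}}|\mathbf u-\mathbf u_b(x_0)|\to0 .
\end{equation}

Let $e$ be a component of $\mathbf u$ or of $-\mathbf u$, with boundary function $e_b$. Let $\lambda>e_b(x_0)$. For large $j$, we have $e<\lambda$ on $\Gamma_{t_j}$ and $e_b<\lambda$ on $\partial\mathcal O\cap\overline{B_{t_j}(x_0)}$.

Suppose that $e>\lambda$ at some point of $B_{t_j}(x_0)\cap\mathcal O$. The connected component of $\{e>\lambda\}$ containing this point stays in the ball. By the maximum principle, it has a limit point $x_1\in\partial\mathcal O$. Being connected, it meets every sufficiently small arc centred at $x_1$. Since $e_b(x_1)<\lambda$, this contradicts \eqref{arcs} at $x_1$.

So $\limsup_{x\to x_0}e(x)\le e_b(x_0)$ for each choice of $e$, which proves the lemma.
\end{proof}

\end{document}
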